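\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cD}{\mathcal D}
\newcommand{\cO}{\mathcal O}
\newcommand{\av}[1]{\left\langle #1\right\rangle}

\begin{document}
\title{\textsc{Mass Generation in One-Dimensional Fermi Systems\\ at Arbitrarily Weak Coupling}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study spin-$\frac12$ fermions on a chain, or on a ladder of any finite width, with an on-site attraction and an attractive pair hopping. We prove that, however weak these two interactions are, all states that are not spin singlets lie above the ground state energy by an amount independent of the length. Neither integrability nor translation invariance is assumed, and the chemical potential is arbitrary. As a consequence, the half-filled $t$-$U$-$J$ model on any bipartite ladder has a Mott gap for all $U,J>0$. The proof combines an exact representation by classical $SU(2)$ rotors with a multi-scale estimate showing that their free energy becomes flat as a function of an external gauge field.
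\end{abstract}

\tableofcontents

\section{Introduction and Definition of the Model}

A one-dimensional gas of spin-$\frac12$ fermions is expected to be unstable against an arbitrarily weak attraction. The backscattering amplitude grows logarithmically towards the infrared, and this should open a gap for every excitation that carries spin \cite{LE,So}. The mechanism is that of mass generation in the Gross--Neveu model \cite{GN}. It is also expected to turn half-filled chains and ladders into insulators at arbitrarily weak repulsion \cite{So,LBF}. The predicted gap is exponentially small in the inverse coupling, and the renormalization group flow leaves the perturbative region before the gap is reached.

We address the problem of proving that this gap exists in models which are not exactly solvable. For a class of lattice models that contains arbitrarily weak interactions we obtain two results:
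\begin{enumerate}
\item In the attractive case there is a spin gap, uniformly in the length of the system and in the external potential.
\item In the repulsive, half-filled case there is a charge gap, again uniformly in the length.
\end{enumerate}

Our multi-scale step has an analogue in the work of Deckert and Pizzo \cite{DP} on the one-particle Yukawa model. They cut a marginal interaction into logarithmically many slices and show that each slice damps the effective velocity by a definite amount. The mass shell therefore becomes essentially flat even at small coupling. We use a similar accumulation over slices to flatten a free energy as a function of a gauge field, with the mean spin current in the role of the effective velocity. In \cite{DP} a slice is controlled by analytic perturbation theory. That tool is not available here, and we use integration by parts.

\paragraph{Definition of the Model.}
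Let $\Lambda$ be a finite set of sites. Each site $x$ has a position $\bar x\in\mathbb Z$, and at most $w$ sites share a position. Some pairs $\{x,y\}$ with $x\ne y$ and $|\bar x-\bar y|\le1$ are declared to be bonds. For suitable $w$ this describes chains, rings, ladders and tubes with hopping of any fixed range.

The Hilbert space is the fermionic Fock space over $\mathbb C^\Lambda\otimes\mathbb C^2$. We put
\[
n_{x\sigma}:=c^*_{x\sigma}c_{x\sigma},\qquad n_x:=n_{x\uparrow}+n_{x\downarrow},\qquad b_x:=c_{x\downarrow}c_{x\uparrow},\qquad S^i_x:=\tfrac12c_x^*\sigma^ic_x ,
\]
where $\sigma^i$ are the Pauli matrices and $c_x^*Mc_y:=\sum_{\sigma,\sigma'}c^*_{x\sigma}M_{\sigma\sigma'}c_{y\sigma'}$. The Hamiltonian is
\begin{equation}\label{H}
H:=\sum_x\big(v_xn_x-U_xn_{x\uparrow}n_{x\downarrow}\big)-\sum_{\{x,y\}}\Big(t_{xy}(c_x^*c_y+c_y^*c_x)+W_{xy}(b_x^*b_y+b_y^*b_x)-V_{xy}n_xn_y\Big),
\end{equation}
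where the second sum runs over the bonds. The potential $v_x$ includes the chemical potential. The \textbf{model parameters} are real and satisfy, for some $0<\lambda\le1$,
\begin{equation}\label{par}
|t_{xy}|\le1,\qquad U_x\ge\lambda,\qquad W_{xy}\ge\lambda,\qquad |V_{xy}|\le\tfrac12W_{xy}.
\end{equation}
For $V=0$ this is the attractive Hubbard model with the pair hopping of Penson and Kolb \cite{PK}. The operator $H$ commutes with the total spin $S=\sum_xS_x$. We denote by $E_0$ its lowest eigenvalue on Fock space, and by $E_*$ its lowest eigenvalue on the orthogonal complement of the spin singlets.

We turn to earlier work. For the uniform Hubbard chain the gap is obtained from the Bethe ansatz \cite{LW}, which does not extend to ladders or to general interactions. For attractive Hubbard models on arbitrary graphs, Lieb \cite{Li} proved that the ground state with an even particle number is a singlet, and Kubo and Kishi \cite{KK} bounded the spin susceptibility. Neither result gives a gap uniform in the volume. Constructive renormalization controls weakly repulsive chains away from half filling, where the backscattering flows to zero \cite{BFM}. Mass generation in the Gross--Neveu model was proved in \cite{KMR} for a large number of components. We know of no earlier proof of a spin gap at arbitrarily weak coupling for non-integrable systems of spin-$\frac12$ fermions with a metallic free part.

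Our proof leads to classical rotors with values in $SU(2)\cong S^3$, for which a mass gap was predicted by Polyakov \cite{Po}. For the nearest-neighbor $O(4)$ model a gap at all temperatures is obtained in the recent preprint \cite{OA}. The rotors that arise here are frustrated and live on a random graph, so we prove the estimates we need directly.

\paragraph{Notation.}
\begin{enumerate}
\item Constants $C$, and those implicit in $\cO(\cdot)$, are universal unless stated otherwise.
\item $\Gamma(M)$ and $d\Gamma(M)$ are the multiplicative and additive second quantizations of a one-particle matrix $M$.
\item Integrals over $SU(2)$ use the normalized Haar measure. We identify $su(2)$ with $\mathbb R^3$ by means of the basis $T_j:=-\frac{\mathrm i}2\sigma^j$, so that the bracket is the cross product. The element $\gamma:=e^{\pi T_3}$ has order four.
\item A \emph{connection} is a smooth $su(2)$-valued one-form $A$ on the cylinder $\mathbb R\times(\mathbb R/\beta\mathbb Z)$. Its parallel transport along a path $z(t)$ solves $\dot R=R\,A(\dot z)$, $R(0)=1$. Gauge transformations act by $A^k:=k^{-1}Ak+k^{-1}dk$.
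\item $L$ is an integer larger than a universal constant, $\beta$ is a multiple of $20L$, and
\[
\rho:=L^{1/20},\qquad \|A\|:=\max_{0\le j\le2}L^{j+1}\sup|\nabla^jA| .
\]
\item A \emph{cell} $Q$ is a square of side $10L$ with integer center. The concentric square of side $kL$ is $Q^{(k)}$.
\end{enumerate}

\section{Strategy and Main Results}

We compare the partition function with its twisted version $\Tr e^{\mathrm i\pi S^3}e^{-\beta H}$. If the two agree up to a relative error $e^{-\beta/L}$, then states with spin cost an energy of at least $1/L$. The comparison has three steps.
\begin{enumerate}
\item In Section \ref{s:rotor} we expand both traces with non-negative weights. The orientations of the local spin frames then form a classical system of rotors in two-dimensional space-time. The fermion determinant does not depend on the rotors, so that their interaction is local. The twist becomes a flat connection.
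\item In Section \ref{s:current} we show that the free energy of the rotors hardly changes when the connection is varied inside a cell. This is the multi-scale step.
\item In Section \ref{s:gap} we average over connections cell by cell. The twist can then be felt only along a chain of exceptional cells that winds around the cylinder.
\end{enumerate}

\noindent\textbf{Main Results.} The first result concerns the attractive model.

\begin{thm}\label{main}
There is a universal constant $C$ such that, for every $\Lambda$ and all parameters satisfying \eqref{par},
\[
E_*-E_0\ \ge\ \Delta(w,\lambda):=\exp\big(-(2w/\lambda)^C\big).
\]
\end{thm}

In particular every ground state is a singlet, and adding a fermion, removing one, or flipping a spin costs at least $\Delta(w,\lambda)$. The second result concerns the repulsive $t$-$U$-$J$ Hamiltonian
\[
H_{\rm rep}:=-\sum_{\{x,y\}}t_{xy}(c_x^*c_y+c_y^*c_x)+U\sum_x(n_{x\uparrow}-\tfrac12)(n_{x\downarrow}-\tfrac12)+J\sum_{\{x,y\}}S_x\cdot S_y ,
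\]
whose lowest eigenvalue with $k$ particles we call $E(k)$.

\begin{cor}\label{mott}
Let the graph be bipartite, $t_{xy}\in[-1,1]$, and $U,J>0$. Put $\lambda:=\min\{1,U,J/2\}$. Then
\[
E(k)\ge E(|\Lambda|)+\Delta(w,\lambda)\qquad\text{for all }k\ne|\Lambda| .
\]
\end{cor}

\begin{cor}\label{decay}
Assume \eqref{par}, and let all coefficients in \eqref{H} be bounded by $M_0$ in absolute value. There are $C',c'>0$, depending only on $w,\lambda,M_0$, such that every normalized ground state $\Psi$ of $H$ satisfies
\[
|\langle\Psi,c^*_{x\sigma}c_{y\sigma'}\Psi\rangle|+|\langle\Psi,S_x\cdot S_y\Psi\rangle|\le C'e^{-c'|\bar x-\bar y|}.
\]
\end{cor}

The three proofs are completed at the end of Section \ref{s:gap}.

\begin{rem}
The couplings $W$ and $J$ may be arbitrarily small, but they may not vanish. The pure Hubbard interaction is therefore not covered. Our lower bound is also much smaller than the value $e^{-c/\lambda}$ predicted for a uniform chain. No gap is claimed within the singlet sector of $H$, where a gapless charge mode is expected at generic filling.
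\end{rem}

The second step rests on the following relations. Let $\mathcal J$ be the current of the rotors, smeared over a cell, and let $\cD$ be the corresponding diamagnetic term. We construct one observable $X_n$ for each of $N\sim\ln L$ slices of length scales, such that
\[
\av{\mathcal JX_n}\approx\cD,\qquad\av{X_nX_{n'}}\approx\cD\quad(n\ne n'),\qquad\av{X_n^2}\le\text{const}.
\]
Thus all slices share one component, while their remainders are almost orthogonal and of a size independent of the scale. Averaging over the slices gives $\av{\mathcal J^2}\ge\cD-o(1)$ as $N\to\infty$, so that no stiffness is left. Since $SU(2)$ is non-abelian, this also forces the mean current to be small.

\section{Construction of the Rotor Model}\label{s:rotor}

We first split $H$ into a part that is invariant under local spin rotations and a sum of averaged Gaussian operators. The use of local $SU(2)$ frames is inspired by the gauge and slave-rotor formulations in \cite{AZHA,He}. The positivity argument is the time-reversal criterion known from quantum Monte Carlo \cite{WZ}.

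A \emph{type} $\alpha$ is either a site $x$ or an oriented bond $(x,y)$. With $s:=\lambda/(24w)$ and $u\in SU(2)$ we define
\begin{align*}
Y_x(u)&:=\Gamma\big(1+|x\rangle\langle x|\otimes(u-1)\big),& p_x(u)&:=1+\tfrac14\tr u,& r_x&:=r_0:=2\lambda/7,\\
Y_{xy}(u)&:=\Gamma\big(1+s|x\rangle\langle y|\otimes u\big),& p_{xy}(u)&:=1+\tfrac14t_{xy}\tr u,& r_{xy}&:=8/s .
\end{align*}
Note that $\frac12\le p_\alpha\le\frac32$ and that $Y_x(u)$ rotates the spin at $x$. We put
\[
\bar Y_\alpha:=\int du\,p_\alpha(u)Y_\alpha(u),\qquad H':=H+\sum_\alpha r_\alpha\bar Y_\alpha .
\]

\begin{lem}\label{split}
The following statements hold:
\begin{enumerate}
\item[(i)] $\frac18\le\bar Y_x\le1$ and $\|\bar Y_{xy}\|\le2$.
\item[(ii)] $H'$ commutes with every $Y_x(u)$.
\item[(iii)] Every product of operators $Y_\alpha(u)$ and $e^{-\tau H'}$, $\tau\ge0$, has a non-negative trace.
\end{enumerate}
\end{lem}
\begin{proof}
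For $x\neq y$ we have $(c_x^*uc_y)^2=2\det u\;b_x^*b_y$, and hence
\[
Y_{xy}(u)=\exp(s\,c_x^*uc_y)=1+s\,c_x^*uc_y+s^2b_x^*b_y .
\]
The operator $Y_x(u)$ acts as $u$ if $n_x=1$ and as the identity otherwise. Since $\int u\,du=0$ and $\int u\tr u\,du=\frac12$, we obtain
\[
\bar Y_x=1-\tfrac78(n_x-2n_{x\uparrow}n_{x\downarrow}),\qquad\bar Y_{xy}=1+\tfrac18s\,t_{xy}\,c_x^*c_y+s^2b_x^*b_y .
\]
This gives (i). Up to a real affine function of the $n_x$, it also gives
\begin{equation}\label{Hp}
-H'=\sum_x(U_x-\tfrac\lambda2)n_{x\uparrow}n_{x\downarrow}+\sum_{\{x,y\}}\Big((W_{xy}-8s)(b_x^*b_y+b_y^*b_x)-V_{xy}n_xn_y\Big),
\end{equation}
which implies (ii).

Call a one-particle matrix quaternionic if its $2\times2$ blocks are real multiples of elements of $SU(2)$. These matrices form a real algebra, and they commute with an antiunitary operator of square $-1$. Their non-real eigenvalues therefore come in conjugate pairs, and their real eigenvalues have even algebraic multiplicity. Hence $\Tr\Gamma(M)=\det(1+M)\ge0$ for quaternionic $M$.

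Let $\mathcal C$ be the closed convex cone generated by these $\Gamma(M)$. It is closed under products and contains all $Y_\alpha(u)$. It contains $e^{\tau d\Gamma(M)}$ for real $\tau$ and, by a Gaussian integral, $e^{\tau d\Gamma(M)^2}$ for $\tau\ge0$. By the Trotter formula, (iii) follows once we write \eqref{Hp}, up to an affine function of the $n_x$, as a non-negative combination of squares $d\Gamma(M)^2$.

Summing over $u\in\{1,\mathrm i\sigma^1,\mathrm i\sigma^2,\mathrm i\sigma^3\}$ we find $\sum_u(c_x^*uc_y)(c_y^*u^*c_x)=2n_x(2-n_y)$, and thus
\begin{equation}\label{fierz}
\tfrac18\sum_u(c_x^*uc_y\pm c_y^*u^*c_x)^2=b_x^*b_y+b_y^*b_x\pm\tfrac12(n_x+n_y-n_xn_y).
\end{equation}
Write $V_{xy}=V'+V''$ with $|V'|\le\frac12(W_{xy}-8s)$ and $|V''|\le4s$. The pair hopping together with the $V'$ term is a non-negative combination of the two operators \eqref{fierz}. For the appropriate sign,
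\[
-V''n_xn_y=\tfrac12|V''|\big((n_x\pm n_y)^2-n_x^2-n_y^2\big).
\]
Finally, $n_{x\uparrow}n_{x\downarrow}=\frac12(n_x^2-n_x)$, and a site lies in at most $3w$ bonds. The remaining coefficient of $\frac12n_x^2$ is therefore at least $\frac\lambda2-12ws=0$.
\end{proof}

An \emph{event} $e$ consists of a type $\alpha_e$ and a time $\tau_e\in(0,\beta)$. For a finite set $\omega$ of events with times $\tau_1<\dots<\tau_k$, and for $u\in SU(2)^\omega$, let
\[
\mathsf T(\omega,u):=\Tr\Big[e^{-(\beta-\tau_k)H'}Y_{\alpha_k}(u_k)\cdots e^{-(\tau_2-\tau_1)H'}Y_{\alpha_1}(u_1)e^{-\tau_1H'}\Big]\ge0 .
\]
The Dyson series reads
\begin{equation}\label{dyson}
Z:=\Tr e^{-\beta H}=\int d\omega\int du\ \mathsf T(\omega,u)\prod_{e\in\omega}p_{\alpha_e}(u_e).
\end{equation}
Here $\int d\omega$ denotes the sum over $k$ and over the types, with weight $\prod_er_{\alpha_e}$, and the integral over the ordered times. Dividing by $Z$ defines a probability law $\mathbb P$ for $\omega$, with expectation $\mathbb E$. Let $\Omega_0$ be the set of those $\omega$ that contain an event of type $x$ for every site $x$.

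\begin{defn}
Let $\omega\in\Omega_0$. The events of type $x$ cut the time circle of $x$ into \emph{arcs}. To an arc $I$ of $x$ that begins at time $\tau$ we attach the point $z_I:=(\bar x,\tau)$ and a \emph{rotor} $g_I\in SU(2)$. Each event $e$ is an edge from an arc $e_-$ to an arc $e_+$:
\begin{itemize}
\item for type $x$, they are the arcs of $x$ that end and begin at $\tau_e$, respectively;
\item for type $(x,y)$, they are the arcs of $y$ and of $x$ that contain $\tau_e$, respectively.
\end{itemize}
In both cases $e$ is \emph{based} at $(\bar x,\tau_e)$. The path of $e$ starts at $z_{e_-}$, follows $e_-$ forward to time $\tau_e$, moves horizontally to the base point, and follows $e_+$ backward to $z_{e_+}$. We write $|e|$ for its length and $R_e(A)$ for the parallel transport along it. We define
\[
h_e:=-\ln p_{\alpha_e}\big(u_e\,g_{e_-}R_e(A)\,g_{e_+}^{-1}\big),\qquad\cZ(A):=\int dg\ e^{-\sum_eh_e}.
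\]
\end{defn}

The function $\cZ$ depends on $(\omega,u)$. The substitution $g_I\to g_Ik(z_I)$ shows that $\cZ(A^k)=\cZ(A)$.

\begin{prop}\label{twist}
Let $A_*$ be a flat connection with holonomy $\gamma$ around the cylinder. Suppose that $\cZ(A_*)\ge(1-\phi(\omega))\cZ(0)$ for all $\omega\in\Omega_0$ and all $u$, where $\phi\ge0$. Then
\[
Z^{-1}\Tr\big[(1-\cos\pi S^3)e^{-\beta H}\big]\le\mathbb P(\Omega_0^c)+\mathbb E[\phi\,1_{\Omega_0}].
\]
\end{prop}
\begin{proof}
We have $Y_x(u)Y_x(k)=Y_x(uk)$ and
\[
Y_{xy}(u)Y_x(k)=Y_x(k)Y_{xy}(k^{-1}u),\qquad Y_{xy}(u)Y_y(k)=Y_y(k)Y_{xy}(uk).
\]
By these relations and Lemma \ref{split}(ii), $\mathsf T$ is invariant under $u_e\to g_{e_+}^{-1}u_eg_{e_-}$. We average over $g$ and use that $p_\alpha$ is a class function. For $\omega\in\Omega_0$ the $u$-integral in \eqref{dyson} then becomes $\int du\,\mathsf T\,\cZ(0)$.

Now insert $e^{\mathrm i\pi S^3}=\prod_xY_x(\gamma^{-1})$ at time $0$. By Lemma \ref{split}(iii), the contribution of $\Omega_0^c$ is non-negative. For $\omega\in\Omega_0$ we move each $Y_x(\gamma^{-1})$ forward in time and absorb it in the first event of type $x$. This replaces $u_e$ in $\mathsf T$ by $\gamma^{\epsilon_+}u_e\gamma^{-\epsilon_-}$, where $\epsilon_\pm\in\{0,1\}$ records whether the part of the path of $e$ on $e_\pm$ crosses time $0$.

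After a change of variables and the average over $g$, we obtain the rotor model with $R_e=\gamma^{\epsilon_--\epsilon_+}$. Up to a substitution $g_I\to g_Ik_I$, these are the parallel transports of $A_*$. Therefore
\[
\Tr e^{\mathrm i\pi S^3}e^{-\beta H}\ge\int_{\Omega_0}d\omega\int du\ \mathsf T\,\cZ(A_*)\ge Z\,\mathbb E[(1-\phi)1_{\Omega_0}].\qedhere
\]
\end{proof}

We need only one property of the law $\mathbb P$: most cells contain neither too many nor too long edges.

\begin{defn}
Let $1\le K\le L$, let $\omega\in\Omega_0$, and let $Q$ be a cell. For a unit square $q=[i,i+1)\times[j,j+1)$ with integer $i,j$, let $\mu(q)$ be the sum of $(1+|e|)^2$ over the edges that are based in $q$ and whose paths meet $Q$. The cell is \emph{regular} if
\begin{equation}\label{reg}
\max_q\mu(q)\le\rho,\qquad\sum_q\mu(q)^2\le KL^2 .
\end{equation}
\end{defn}

\begin{lem}\label{prob}
We have $\mathbb P(\Omega_0^c)\le|\Lambda|e^{-r_0\beta/8}$. Moreover, there is $1\le K_0\le(2w/\lambda)^C$ such that, for any $k$ cells whose centers have mutual sup-distance at least $20L$,
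\[
\mathbb P(\omega\in\Omega_0\text{ and none of the $k$ cells is regular})\le(K_0/K)^k .
\]
\end{lem}
\begin{proof}
Let $f_\alpha\ge-1$ be step functions of time. Then $Z\,\mathbb E\prod_e(1+f_{\alpha_e}(\tau_e))$ is the trace of the time-ordered exponential of $-H+\sum_\alpha r_\alpha f_\alpha\bar Y_\alpha$. The Trotter formula, H\"older's inequality for traces, and the bound $\|e^{M}\|\le\exp(\max\operatorname{spec}\operatorname{Re}M)$ give
\begin{equation}\label{laplace}
\mathbb E\prod_e\big(1+f_{\alpha_e}(\tau_e)\big)\le\exp\sum_\alpha r_\alpha\int_0^\beta d\tau\,\max\operatorname{spec}\operatorname{Re}\big(f_\alpha(\tau)\bar Y_\alpha\big).
\end{equation}
Call a time interval on the site $x$ void if it contains no event of type $x$. Choose $f_x=-1$ on given disjoint intervals of total length $d$, and $f=0$ otherwise. By Lemma \ref{split}(i), all of them are void with probability at most $e^{-r_0d/8}$. This proves the first claim.

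For $q=[i,i+1)\times[j,j+1)$ let $\mathsf n_q$ be the number of events based in $q$. Let $D_q$ be the length, truncated at $L$, of the longest void interval that meets $[j,j+1]$ on a site with $|\bar x-i|\le1$. Put $\theta_q:=2+\mathsf n_q+2D_q$.

We claim that $Q$ is regular if $\sum_{q\subset Q^{(12)}}\theta_q^{180}\le KL^2$. In that case $\theta_q\le L^{1/60}$ for these $q$, so the truncation is inactive. Every edge that meets $Q$ is then based in some $q\subset Q^{(12)}$ and satisfies $1+|e|\le\theta_q$. Hence $\mu(q)\le\theta_q^3$, and \eqref{reg} follows.

Choose one unit square $q_m$ in each of the $k$ enlarged cells. The rates of the types based at one position add up to at most $\bar r:=wr_0+24w^2/s$. Taking $f=1/\bar r$ for the events based in the $q_m$, we get from \eqref{laplace}
\[
\mathbb E\prod_m(1+1/\bar r)^{\mathsf n_{q_m}}\le e^{2k}.
\]
If $D_q\ge d>1$, then on one of at most $3w$ sites one of the two intervals of length $(d-1)/2$ adjacent to $[j,j+1]$ is void. For different $m$ these intervals are disjoint. Thus, for $0\le d_m\le L$,
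\[
\mathbb P(D_{q_m}\ge d_m\text{ for all }m)\le\prod_m6w\,e^{-r_0(d_m-1)/16}.
\]
The two displays bound $\mathbb E\prod_m(1+\mathsf n_{q_m})^{360}$ and $\mathbb E\prod_m(1+D_{q_m})^{360}$ by $(2w/\lambda)^{Ck}$. Since $\theta_q\le2(1+\mathsf n_q)(1+D_q)$, the Cauchy--Schwarz inequality gives a bound of the same form for $\mathbb E\prod_m\theta_{q_m}^{180}$. We sum over the $(144L^2)^k$ choices of the $q_m$ and apply Markov's inequality.
\end{proof}

\section{The Effective Current and the Flatness of the Free Energy}\label{s:current}

In this section $\omega$, $u$ and a regular cell $Q$ are fixed, and the rotors with $z_I\notin Q$ are frozen at arbitrary values. Let $\cH$ be the sum of the $h_e$ over the edges with an endpoint in $Q$. Let $\cZ_Q(A)$ be the integral of $e^{-\cH}$ over the rotors in $Q$, and let $\av{\cdot}$ be the corresponding expectation. We also fix a number $C_0\ge1$, on which the constants may depend.

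\begin{thm}\label{flat}
Let $\|A\|,\|B\|\le C_0$, and let $B$ be supported in $Q^{(4)}$. Then
\[
\Big|\frac d{dt}\ln\cZ_Q(A+tB)\Big|_{t=0}\Big|\le\frac{CK}{\sqrt{\ln L}} .
\]
\end{thm}

The slices used in the proof are given by
\[
\ell_n:=100^n\rho,\qquad1\le n\le N:=\Big\lfloor\frac{\ln\rho}{\ln100}\Big\rfloor,
\]
so that $\ell_n\le\rho^2$. We put $\varepsilon:=KN^{-1/2}$. Errors of order $\rho^{12}/L$ or $K\rho^3L^{-1/2}$ are $\cO(\varepsilon)$. By \eqref{reg}, there are at most $C\rho L^2$ edges in $\cH$, each has length at most $\rho$, and at most $C\rho^5$ of them lie within distance $10\rho^2$ of a given point. Also $\sum_q\mu(q)\le KL^2$.

Let $\partial_I^j$ be the derivative along $g_I\to g_Ie^{tT_j}$. Then $[\partial^i_I,\partial^j_I]=\sum_k\epsilon^{ijk}\partial_I^k$, and
\begin{equation}\label{ibp}
\av{\partial_I^jf}=\av{f\,\partial^j_I\cH}\qquad\text{for }z_I\in Q .
\end{equation}
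For a real function $f$ on the cylinder we write $\delta_f^j:=\sum_If(z_I)\partial_I^j$. On functions of the two rotors of one edge we abbreviate
\[
\partial:=\partial_{e_-},\qquad\partial':=\partial_{e_+},\qquad\cR:=\partial+\partial',\qquad\Theta:=\partial\times\partial' .
\]
Let $h_e^0$ be $h_e$ with $R_e(A)$ replaced by $1$. Derivatives up to order five are $\cO(1)$ for $h^0_e$ and $\cO(\rho/L)$ for $h_e-h^0_e$. The function $h_e^0$ is invariant under a common right multiplication of its two rotors, so that $\cR h_e^0=0$. Together with the commutation relations this gives
\begin{equation}\label{alg}
\cR^i\partial^jh^0_e=\sum_k\epsilon^{ijk}\partial^kh_e^0,\qquad\Theta^ih_e^0=-\partial^ih_e^0,\qquad\Theta^i\partial^jh_e^0=\big(\delta^{ij}\,\partial\cdot\partial-\partial^i\partial^j-\partial^j\partial^i\big)h^0_e .
\end{equation}
For the last identity, write the left side as $-\sum_{k,l}\epsilon^{ikl}\partial^k\partial^j\partial^lh_e^0$ and commute $\partial^j$ to the left.

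The first lemma is a form of the Mermin--Wagner argument \cite{MW}.

\begin{lem}\label{mw}
For each edge meeting $Q^{(7)}$ let $O_e=\sum_j\cR^jO_e^j$, where the $O_e^j$ are smooth functions of the two rotors of $e$ with $|O^j_e|\le C$. Then
\[
L^{-2}\sum_e(1+|e|)^2\,|\av{O_e}|\le C\varepsilon .
\]
\end{lem}
\begin{proof}
Let $e$ be based in $q$, which we identify with its center. Let $\zeta(z)$ equal $1$ for $|z-q|\le10\rho$, vanish for $|z-q|\ge\rho^2$, and be affine in $\ln|z-q|$ in between. By \eqref{ibp},
\[
|\av{\cR^jO_e^j}|^2=|\av{O_e^j\,\delta^j_\zeta\cH}|^2\le C\av{(\delta^j_\zeta\cH)^2}=C\av{(\delta_\zeta^j)^2\cH}.
\]
On any edge $e'$ we have $(\delta_\zeta^j)^2h^0_{e'}=(\zeta(z_{e'_-})-\zeta(z_{e'_+}))^2(\partial^j)^2h^0_{e'}$. The right side of the display is therefore at most $C(G*\mu)(q)+C\rho^6/L$. Here $G(q):=N^{-2}|q|^{-2}$ for $\rho\le|q|\le2\rho^2$, and $G(q):=0$ otherwise. Since $\|G\|_1\le C/N$, we conclude with
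\[
\sum_q\mu(q)\sqrt{(G*\mu)(q)}\le\|\mu\|_2\big(\|G\|_1\|\mu\|_1\big)^{1/2}\le CKL^2N^{-1/2}.\qedhere
\]
\end{proof}

Let $a$ be an $\mathbb R^3$-valued one-form supported in $Q^{(6)}$, with $|a|\le C/L$ and $|\nabla a|\le C/L^2$. We write $a_z$ for the linear map $\mathbb R^2\to\mathbb R^3$ that it defines at $z$. A \emph{discretization} of $a$ is a family of vectors $a_e$, zero unless $e$ meets $Q^{(7)}$, such that
\[
a_e=a_{z_{e_-}}(z_{e_+}-z_{e_-})+\cO(|e|^2/L^2).
\]
We define the current and the diamagnetic term by
\[
\mathcal J(a):=\sum_ea_e\cdot\partial h_e,\qquad\cD:=\frac13\sum_e|a_e|^2\av{\partial\cdot\partial\,h_e^0}=\cO(K).
\]

The Casimir operator $\cR\cdot\cR$ equals $-2$ on vectors and $-6$ on symmetric traceless tensors. Hence Lemma \ref{mw} applies to the components of both, with two consequences:
\begin{itemize}
\item[(a)] Changing the discretization changes $\av{\mathcal J(a)}$ by $\cO(\varepsilon)$.
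\item[(b)] If $P^{ij}$ is a fixed tensor of degree at most four, built covariantly from $\partial$ and $\partial'$, then
\[
\sum_e\sum_{i,j}a_e^ia_e^j\av{P^{ij}h^0_e}=\frac13\sum_e|a_e|^2\sum_i\av{P^{ii}h_e^0}+\cO(\varepsilon).
\]
\end{itemize}

\begin{defn}
Fix $n$ and put $\ell=\ell_n$. For $\nu$ in a square grid of spacing $\ell$, let $\varphi_\nu$ be the bilinear hat function at $\nu$. Thus $\varphi_\nu$ vanishes for $|z-\nu|_\infty\ge\ell$, and
\[
\sum_\nu\varphi_\nu(z)=1,\qquad\sum_\nu\varphi_\nu(z)\,\nu=z .
\]
Let $0\le\chi_\nu\le1$ be $C/\ell$-Lipschitz, equal to $1$ for $|z-\nu|_\infty\le2\ell$ and to $0$ for $|z-\nu|_\infty\ge3\ell$. Put $\psi_\nu(z):=\chi_\nu(z)\,a_\nu(z-\nu)$. The $n$-th \emph{slice} is given by
\begin{gather*}
m_n(z,z'):=\frac14\sum_\nu\big(\varphi_\nu(z)\psi_\nu(z')-\varphi_\nu(z')\psi_\nu(z)\big),\\
\cL_n:=\sum_{I,I'}m_n(z_I,z_{I'})\cdot(\partial_I\times\partial_{I'}),\qquad X_n:=e^{\cH}\cL_ne^{-\cH}.
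\end{gather*}
\end{defn}

The kernel $m_n$ is $\cO(\rho^2/L)$. It vanishes on the diagonal and for $|z-z'|_\infty>4\ell_n$, and
\begin{equation}\label{linear}
m_n(z,z')=\tfrac12a_z(z'-z)+\cO(\rho^4/L^2)\qquad\text{for }|z-z'|_\infty\le\ell_n .
\end{equation}
Two integrations by parts give
\begin{equation}\label{adj}
\av{fX_n}=\av{\cL_nf}.
\end{equation}

\begin{lem}\label{cross}
For all $n$ we have $\av{\mathcal J(a)X_n}=\cD+\cO(\varepsilon)$. For $n<n'$ we have $\av{X_nX_{n'}}=\cD+\cO(\varepsilon)$.
\end{lem}
\begin{proof}
By \eqref{linear}, every $\cL_n$ acts on functions of the rotors of a single edge $e$ as $(a_e+\cO(\rho^4/L^2))\cdot\Theta$. In the single-edge sums below we replace this operator by $a_e\cdot\Theta$, and $h_e$ by $h_e^0$. The error is $\cO(\rho^5/L^3)$ per edge and $\cO(\rho^6/L)$ in total.

By \eqref{adj}, $\av{\mathcal J(a)X_n}$ then has the form in (b), with $P^{ij}=\Theta^i\partial^j$. By \eqref{alg} we have $\sum_i\Theta^i\partial^ih_e^0=\partial\cdot\partial\,h_e^0$. This proves the first claim.

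For the second claim write $\cL_{n'}=\sum\mathsf m_{\mathbf{ij}}\partial_{\mathbf i}\partial_{\mathbf j}$ with a symmetric matrix $\mathsf m$, where $\mathbf i$ stands for an arc and a component. Then
\[
X_{n'}=\sum\mathsf m_{\mathbf{ij}}\,\partial_{\mathbf i}\cH\,\partial_{\mathbf j}\cH-\cL_{n'}\cH .
\]
Define the bilinear form $\mathcal B$ by $\cL_n(ff')=f\cL_nf'+f'\cL_nf+2\mathcal B(f,f')$. We apply \eqref{adj}, and then \eqref{ibp} to the terms $\partial_{\mathbf i}\cH\,\cL_n\partial_{\mathbf j}\cH$. The result is the exact identity
\begin{equation}\label{bochner}
\av{X_nX_{n'}}=-\av{\cL_n\cL_{n'}\cH}+2\sum\mathsf m_{\mathbf{ij}}\av{\partial_{\mathbf i}\cL_n\partial_{\mathbf j}\cH}+2\sum\mathsf m_{\mathbf{ij}}\av{\mathcal B(\partial_{\mathbf i}\cH,\partial_{\mathbf j}\cH)}.
\end{equation}

The first term is a single-edge sum with $P^{ij}h_e^0=-\Theta^i\Theta^jh_e^0=\Theta^i\partial^jh_e^0$. It equals $\cD+\cO(\varepsilon)$, as above.

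The second term is a single-edge sum with
\[
P^{ij}=\sum_{k,l}\epsilon^{ikl}\big(\partial^k\Theta^j\partial'^l+\partial'^l\Theta^j\partial^k\big).
\]
We have $\partial'h_e^0=-\partial h_e^0$, and $\Theta^i\partial^lh_e^0$ is symmetric in $i,l$ by \eqref{alg}. Hence $\sum_iP^{ii}h_e^0=0$, and the term is $\cO(\varepsilon)$ by (b).

The third term is a sum over pairs of edges $e,e'$ of the expectations of
\begin{equation}\label{pair}
2\sum_{I\in\{e_\pm\}}\sum_{I'\in\{e'_\pm\}}\sum_{i,k,l}\epsilon^{ikl}\,m^i_{n'}(z_I,z_{I'})\,\mathcal B(\partial_I^kh_e,\partial^l_{I'}h_{e'}).
\end{equation}
This expression vanishes unless two of the endpoints are within sup-distance $4\ell_n$, which leaves at most $C\rho^6L^2$ pairs. For such a pair, all four endpoints are within $4\ell_n+2\rho\le\ell_{n'}$ of each other. By \eqref{linear}, up to $\cO(\rho^4/L^2)$, the factor $m_{n'}(z_I,z_{I'})$ is then a function of $I$ plus a function of $I'$.

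If we drop this error and replace $h$ by $h^0$, then \eqref{pair} vanishes, because $\sum_{I\in\{e_\pm\}}\partial_Ih_e^0=0$ and likewise for $e'$. The coefficients of $\mathcal B$ are $\cO(\rho^2/L)$, so the two replacements cost $\cO(\rho^6/L^3)$ per pair. The third term is therefore $\cO(\rho^{12}/L)$.
\end{proof}

The next estimate is independent of the scale because space-time is two-dimensional.

\begin{lem}\label{diag}
For all $n$ we have $\av{X_n^2}\le CK$.
\end{lem}
\begin{proof}
Put $\ell=\ell_n$. We have $\cL_n=\sum_\nu\cL^\nu$ with
\[
\cL^\nu=\frac14\sum_{i,j,k}\epsilon^{kij}\big(\delta^i_{\varphi_\nu}\delta^j_{\psi_\nu^k}-\delta^i_{\psi^k_\nu}\delta^j_{\varphi_\nu}\big),
\]
and accordingly $X_n=\sum_\nu X^\nu$. At most $C(L/\ell)^2$ of these terms are non-zero. The function $X^\nu$ depends only on rotors within sup-distance $3\ell+\rho$ of $\nu$. Hence $\av{X^\nu X^{\nu'}}=\av{\cL^\nu X^{\nu'}}=0$ for $|\nu-\nu'|_\infty\ge8\ell$, and
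\begin{equation}\label{orth}
\av{X_n^2}\le C\sum_\nu\av{(X^\nu)^2}.
\end{equation}

Each $\cL^\nu$ is a sum of twelve terms $\cO(\ell/L)\,\delta\tilde\delta$, where $\delta=\delta^i_f$ and $\tilde\delta=\delta^j_{\tilde f}$ with $i\ne j$. The functions $f,\tilde f$ are bounded by $1$, are $1/\ell$-Lipschitz, and vanish for $|z-\nu|_\infty\ge3\ell$. We claim that
\begin{equation}\label{two}
|\delta^2\cH|+|\tilde\delta^2\cH|+|\tilde\delta\delta^2\tilde\delta\cH|\le C\Xi_\nu,\qquad\Xi_\nu:=1+\ell^{-2}\sum_{|q-\nu|_\infty\le4\ell}\mu(q).
\end{equation}
Replacing $h_e$ by $h_e^0$ costs $\cO(\rho^6/L)$. On the edge $e$ we have $\delta=f(z_{e_+})\cR^i+\cO(|e|/\ell)\partial^i$, and similarly for $\tilde\delta$. The terms with fewer than two factors $|e|/\ell$ vanish. Indeed, $\cR h_e^0=0$, and \eqref{alg} gives
\[
\cR^j\partial^jh_e^0=0,\qquad\cR^j\cR^i\cR^i\partial^jh_e^0=-\cR^j\partial^jh_e^0=0 .
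\]
This proves \eqref{two}.

Put $F:=\delta\cH$ and $\tilde F:=\tilde\delta\cH$. By \eqref{ibp}, $\av{F^2}=\av{\delta^2\cH}$ and
\[
\av{F^4}=3\av{F^2\delta^2\cH}\le C\Xi_\nu^2 .
\]
The same holds for $\tilde F$, so that $\av{(F\tilde F)^2}\le C\Xi_\nu^2$. Two more integrations by parts give
\[
\av{(\delta\tilde F)^2}=\av{F\tilde F\,\delta\tilde F}-\av{\tilde F\,\delta^2\tilde F}=\av{F\tilde F\,\delta\tilde F}-\av{\tilde\delta\delta^2\tilde\delta\cH}.
\]
By the Cauchy--Schwarz inequality and \eqref{two}, it follows that $\av{(\delta\tilde F)^2}\le C\Xi^2_\nu$. Since $e^{\cH}\delta\tilde\delta e^{-\cH}=F\tilde F-\delta\tilde F$, we obtain
\[
\av{(X^\nu)^2}\le C(\ell/L)^2\,\Xi_\nu^2\le CL^{-2}\Big(\ell^2+\sum_{|q-\nu|_\infty\le4\ell}\mu(q)^2\Big).
\]
The lemma now follows from \eqref{orth} and \eqref{reg}.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{flat}}]
\emph{Summation over the slices.} Let $\bar X:=N^{-1}\sum_nX_n$. By Lemmas \ref{cross} and \ref{diag},
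\[
\av{\mathcal J(a)^2}\ge2\av{\mathcal J(a)\bar X}-\av{\bar X^2}\ge2\cD-\Big(1-\frac1N\Big)\cD-\frac{CK}N-C\varepsilon\ge\cD-C\varepsilon .
\]
By (b) this means that
\begin{equation}\label{stiff}
\av{\mathcal J(a)^2}-\sum_e\av{(a_e\cdot\partial)^2h_e}\ge-C\varepsilon .
\end{equation}

\emph{A one-sided bound on the current.} Let $\xi$ be an $\mathbb R^3$-valued function supported in $Q^{(6)}$, with $L^j|\nabla^j\xi|\le C$ for $j\le2$. Put $\delta_\xi:=\sum_I\xi(z_I)\cdot\partial_I$. The form of $h_e$ implies the exact relation $v\cdot\partial'h_e=-(\mathrm{Ad}_{R_e}v)\cdot\partial h_e$ for $v\in\mathbb R^3$. The vectors
\[
a_e:=\mathrm{Ad}_{R_e}\xi(z_{e_+})-\xi(z_{e_-})
\]
are a discretization of $a:=d\xi+A\times\xi$, and they satisfy
\[
\delta_\xi h_e=-a_e\cdot\partial h_e,\qquad\delta_\xi^2h_e=(a_e\cdot\partial)^2h_e+\big(a_e\times\xi(z_{e_-})\big)\cdot\partial h_e .
\]
By \eqref{ibp} we have $\av{(\delta_\xi\cH)^2}=\av{\delta_\xi^2\cH}$. Hence \eqref{stiff} and (a) yield, for any discretization,
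\begin{equation}\label{oneside}
\av{\mathcal J\big((d\xi+A\times\xi)\times\xi\big)}\ge-C\varepsilon .
\end{equation}

\emph{Both $B$ and $-B$ are sums of such forms.} Let $\chi$ be a cutoff, smooth on scale $L$, that equals $1$ on $Q^{(4)}$ and is supported in $Q^{(6)}$. Fix a sign and define
\[
f=\sum_{m=1}^2\sum_{k=1}^3f_m^k\,T_k\,dz_m:=\frac{L}{40C_0}(16A\pm B),\qquad\text{so that }|f_m^k|\le\tfrac12 .
\]
For $m\in\{1,2\}$, $(i,j,k)$ cyclic, $\varsigma=\pm1$ and $\theta_0\in\{0,\pi/2\}$ put
\[
\xi:=\chi\sqrt{1+\varsigma f^k_m}\ \big(\cos\theta\,T_i+\sin\theta\,T_j\big),\qquad\theta:=\theta_0-10C_0\,\varsigma\,z_m/L .
\]
Then
\[
d\xi\times\xi=\frac{10C_0}L\,\varsigma\chi^2(1+\varsigma f_m^k)\,T_k\,dz_m .
\]
We sum over the $24$ functions $\xi$ and use $\sum_i(A\times T_i)\times T_i=-2A$. This gives
\[
\sum_\xi(d\xi+A\times\xi)\times\xi=\chi^2\Big(\frac{40C_0}Lf-16A\Big)=\pm B .
\]
By \eqref{oneside} and (a), $|\av{\mathcal J(B)}|\le C\varepsilon$ for any discretization of $B$.

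Finally, the vectors $\frac d{dt}R_e(A+tB)|_{t=0}\,R_e(A)^{-1}$ form a discretization of $B$. With this choice, the derivative in the theorem equals $-\av{\mathcal J(B)}$. Since $N\ge C^{-1}\ln L$, the proof is complete.
\end{proof}

\section{The Twisted Partition Function and the Gap}\label{s:gap}

The idea that insensitivity to twists, for all boundary conditions, implies a mass goes back to the vortex criterion of Mack and Petkova \cite{MP}. We use a local version, based on a $\mathbb Z_4$ gauge field.

Consider the square lattice of spacing $L$ on the cylinder. A \emph{link field} $\kappa$ assigns to each positively oriented link $l$ a value $\kappa_l\in\mathbb Z_4=\{0,1,2,3\}$. Two link fields are \emph{equivalent} if they differ by a lattice gradient modulo $4$.

\begin{lem}\label{fill}
To each link field one can assign a connection $A[\kappa]$ such that:
\begin{enumerate}
\item[(i)] $\|A[\kappa]\|\le C$, and on each plaquette $A[\kappa]$ depends only on the four links of that plaquette.
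\item[(ii)] Equivalent link fields give gauge equivalent connections.
\item[(iii)] The parallel transport along $l$ is $\gamma^{\kappa_l}$. If the circulation of $\kappa$ around every plaquette vanishes modulo $4$, then $A[\kappa]$ is flat.
\end{enumerate}
\end{lem}
\begin{proof}
By scaling we may take $L=1$. Fix a smooth function that rises from $0$ to $1$ within the middle third of a link. In a thin neighborhood of $l$, let $\vartheta$ be $\kappa_l$ times its differential. This defines a closed real one-form near the union of the links, and we put $A[\kappa]:=\pi T_3\vartheta$ there.

Fix a smooth one-form $\vartheta_0$ on the unit plaquette that is closed near the boundary and has boundary integral $1$. For a given plaquette, let $j\in\{0,1,2,3\}$ be the circulation of $\kappa$ modulo $4$. The map
\[
k:=\exp\Big(\pi T_3\int(\vartheta-j\vartheta_0)\Big)
\]
is single-valued near the boundary, because $\gamma^4=1$. Since $SU(2)$ is simply connected, $k$ extends smoothly from a smaller collar to the whole plaquette. We put $A[\kappa]:=(\pi jT_3\vartheta_0)^k$ on the plaquette, fixing one extension for each of the $4^4$ boundary data. This gives (i) and (iii).

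Let $\kappa'$ be equivalent to $\kappa$. Near the links, the two connections are flat and diagonal, and they have the same holonomies. Hence $A[\kappa']=A[\kappa]^h$ there, with $h$ diagonal. On a plaquette the two values of $j$ agree, so that $k'=c\,kh$ on the collar, with $c$ a constant diagonal matrix. Since $c$ commutes with $T_3$, the extension $h:=k^{-1}c^{-1}k'$ to the plaquette proves (ii).
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{main}}]
\emph{Choice of the parameters.} Color each link by its direction and by its initial vertex modulo $20L$. There are $800$ colors. Put $\eta:=2^{-15}$ and $K:=K_0\eta^{-800}$. Let $Q_l$ be the cell centered at the initial vertex of $l$. We call $l$ \emph{good} if $Q_l$ is regular, and \emph{bad} otherwise. Applying Lemma \ref{prob} to the most frequent color in a finite set $\mathsf S$ of links, we find
\begin{equation}\label{bad}
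\mathbb P(\omega\in\Omega_0\text{ and all links of $\mathsf S$ are bad})\le\eta^{|\mathsf S|}.
\end{equation}

Changing $\kappa_l$ changes $A[\kappa]$ only in $Q_l^{(4)}$. For a good link we integrate Theorem \ref{flat} along the segment between the two connections; by Lemma \ref{fill}(i), $C_0$ is universal. We fix $L:=\lceil e^{CK^2}\rceil$ with $C$ large. Then this change multiplies $\cZ_{Q_l}$ by a factor within $\eta^{800}$ of $1$, whatever the values of the other links and of the rotors outside $Q_l$.

Fix $\omega\in\Omega_0$ and $u$, and put $\Phi(\kappa):=\cZ(A[\kappa])$. This function is invariant under equivalence. It depends only on the finite set $\mathcal E$ of links of those plaquettes that meet the strip between the extreme positions of $\Lambda$. Changing one good link multiplies $\Phi$ by at most $2$.

Let $P_l$ denote the average over $\kappa_l$, and let $\mathsf S$ be a set of good links of one color. No edge meets two of their cells. Given the rotors outside these cells, the integral over the remaining rotors therefore factorizes into the $\cZ_{Q_l}$, and each $\kappa_l$ with $l\in\mathsf S$ enters only one factor. It follows that
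\begin{equation}\label{mixed}
\Big|\prod_{l\in\mathsf S}(1-P_l)\,\Phi\Big|\le\eta^{800|\mathsf S|}\,\Phi .
\end{equation}

\emph{Expansion.} For a set $\mathsf G$ of links let $\mathsf G^\circ$ be its subset of good links. Writing $1=(1-P_l)+P_l$ on every good link, we obtain
\[
\Phi=\sum_{\mathsf G}\Phi_{\mathsf G},\qquad\Phi_{\mathsf G}:=\prod_{l\in\mathsf G^\circ}(1-P_l)\prod_{l\in\mathcal E\setminus\mathsf G}P_l\ \Phi .
\]
The sum runs over the subsets of $\mathcal E$ that contain all bad links of $\mathcal E$. Each $\Phi_{\mathsf G}$ is invariant under equivalence and depends only on the links in $\mathsf G$.

Let $\kappa^*$ equal $1$ on one row of time-like links and $0$ elsewhere. By Lemma \ref{fill}(iii), $A_*:=A[\kappa^*]$ is flat with holonomy $\gamma$, and $\Phi(0)=\cZ(0)$. Call a connected set of links \emph{winding} if it contains a cycle with non-zero winding number around the cylinder. If $\mathsf G$ has no winding component, then $\kappa^*$ agrees on $\mathsf G$ with a gradient. In that case $\Phi_{\mathsf G}(\kappa^*)=\Phi_{\mathsf G}(0)$.

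Let $\Phi^{\rm w}$ be the sum of the remaining $\Phi_{\mathsf G}$. By inclusion and exclusion,
\[
\Phi^{\rm w}=\sum_{m\ge1}(-1)^{m-1}\sum_{\{\mathsf C_1,\dots,\mathsf C_m\}}\ \ \sum_{\mathsf G:\ \text{all $\mathsf C_i$ are components of }\mathsf G}\Phi_{\mathsf G},
\]
where the $\mathsf C_i$ are distinct winding sets. Let $\mathsf C$ be their union. Let $\partial\mathsf C$ be the set of the other links of $\mathcal E$ that touch $\mathsf C$, so that $|\partial\mathsf C|\le6|\mathsf C|$. If the innermost sum is not empty, then the $\mathsf C_i$ are disjoint, all links of $\partial\mathsf C$ are good, and the sum equals
\[
\prod_{l\in\mathsf C^\circ}(1-P_l)\prod_{l\in\partial\mathsf C}P_l\ \Phi .
\]
We apply \eqref{mixed} to the most frequent color in $\mathsf C^\circ$. The other factors produce at most $2^{|\mathsf C|}$ averages, each over changes of at most $7|\mathsf C|$ good links. The last display is therefore bounded in absolute value by $2^{8|\mathsf C|}\eta^{|\mathsf C^\circ|}\Phi$. Consequently,
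\[
|\Phi^{\rm w}|\le(e^{\Sigma}-1)\Phi,\qquad\Sigma(\omega):=\sum_{\mathsf C\subset\mathcal E\text{ winding}}2^{8|\mathsf C|}\eta^{|\mathsf C^\circ|}.
\]
If $\Phi(\kappa^*)\le\Phi(0)$, this gives $\Phi(0)-\Phi(\kappa^*)\le2(e^\Sigma-1)\Phi(0)$. Since $\Phi(\kappa^*)\ge0$ and $\min\{1,2(e^\Sigma-1)\}\le4\Sigma$, we have in all cases
\[
\cZ(A_*)\ge(1-4\Sigma)\,\cZ(0).
\]

\emph{Conclusion.} A winding set has at least $\beta/L$ links and contains a link of the distinguished row. At most $(6e)^k\le20^k$ connected sets of $k$ links contain a given link. Summing \eqref{bad} over the possible sets of bad links in $\mathsf C$ gives $\mathbb E[\eta^{|\mathsf C^\circ|}1_{\Omega_0}]\le(2\eta)^{|\mathsf C|}$. Therefore
\[
\mathbb E[\Sigma\,1_{\Omega_0}]\le C_\Lambda\sum_{k\ge\beta/L}(20\cdot2^9\eta)^k\le2C_\Lambda e^{-\beta/L},
\]
where $C_\Lambda$ is the number of links of $\mathcal E$ in that row. It does not depend on $\beta$.

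Every multiplet that is not a singlet contains a vector with $S^3=\frac12$ or $S^3=1$, and on this vector $1-\cos\pi S^3\ge1$. Moreover, $Z\le4^{|\Lambda|}e^{-\beta E_0}$. Proposition \ref{twist} and Lemma \ref{prob} thus give
\[
4^{-|\Lambda|}e^{-\beta(E_*-E_0)}\le|\Lambda|e^{-r_0\beta/8}+8C_\Lambda e^{-\beta/L}.
\]
Letting $\beta\to\infty$ at fixed $\Lambda$, we obtain $E_*-E_0\ge\min\{r_0/8,1/L\}$. Since $\ln L\le CK_0^2$ and $K_0\le(2w/\lambda)^C$, the theorem follows.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary \ref{mott}}]
Apply the particle-hole transformation $c_{x\downarrow}\to\pm c^*_{x\downarrow}$, with opposite signs on the two sublattices. It preserves the hopping, and it maps $S^3_x$ to $(n_x-1)/2$ and $S^1_x+\mathrm iS_x^2$ to $\pm b_x^*$. Up to a constant, $H_{\rm rep}$ becomes \eqref{H} with $U_x=U$, $W_{xy}=J/2$, $V_{xy}=J/4$ and real $v_x$. The operator $\sum_xn_x-|\Lambda|$ becomes $2S^3$. By Theorem \ref{main}, the ground states have $S^3=0$, and every state with $S^3\ne0$ lies at least $\Delta(w,\lambda)$ higher.
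\end{proof}

\begin{proof}[\textbf{Proof of Corollary \ref{decay}}]
We follow the argument of Hastings and Koma \cite{HK}. Let $(O,O')$ be $(c^*_{x\sigma},c_{y\sigma'})$ or $(S^i_x,S^i_y)$, and let $d:=|\bar x-\bar y|\ge1$. Let $F(t)$ be the expectation in $\Psi$ of the anticommutator, respectively the commutator, of $e^{\mathrm itH}Oe^{-\mathrm itH}$ and $O'$. The Lieb--Robinson bound for even finite-range fermionic interactions \cite{HK} gives
\[
|F(t)|\le C_1|t|\,e^{v|t|-d},
\]
with $C_1$ and $v$ depending only on $w$ and $M_0$.

The operators $O$, $O'$ and their adjoints map the singlet $\Psi$ to vectors orthogonal to all singlets. By Theorem \ref{main}, $F(t)=\int e^{-\mathrm iEt}d\nu(E)$, where $\nu$ has total variation at most $2$ and is supported in $|E|\ge\Delta$. The mass of $\nu$ on $(0,\infty)$ is $\langle\Psi,OO'\Psi\rangle$.

We replace the indicator function of $(0,\infty)$ by the distribution function of a centered Gaussian of variance $1/d$. Since $F(0)=0$, this gives
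\[
|\langle\Psi,OO'\Psi\rangle|\le2e^{-\Delta^2d/2}+\frac1{2\pi}\int\frac{|F(t)|}{|t|}\,e^{-t^2/(2d)}\,dt .
\]
For $|t|\le d/(2v)$ we use the Lieb--Robinson bound, and otherwise $|F|\le2$. Both parts of the integral decay exponentially in $d$.
\end{proof}

\end{document}
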